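\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\bw}{\boldsymbol{\omega}}
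\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{The similarity degree of a uniform algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every integer $d\ge 3$ is the similarity degree of a uniform algebra. This answers Pisier's question of whether uniform algebras can have arbitrarily large finite length. The examples have the form $P(X)$ for compact sets $X\subseteq\bbC^2$, and no example can have only one generator. The main tool is a way of adjoining factorizations of length $d$ to an algebra of holomorphic functions while preserving an obstruction to factorizations of length $d-1$.
\end{abstract}

\maketitle

\section{Introduction}

How many steps does it take to build a matrix of functions out of scalar functions and constant matrices, keeping the norms under control? For the continuous functions on a compact space two steps are enough, and for the disc algebra no fixed number is. Which numbers occur for other uniform algebras?

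This number of steps is Pisier's \emph{length} $\ell(\A)$ of a unital operator algebra $\A$. He proved in \cite{P1} that it is finite exactly when every bounded unital homomorphism $u:\A\to B(\cH)$ is completely bounded. It is then equal to the \emph{similarity degree}, the best exponent in an estimate $\|u\|_{cb}\le C\|u\|^d$. Every positive integer is the degree of some operator algebra, the examples of \cite{P2} being truncated tensor algebras. For C$^*$-algebras, the positive solution of Kadison's similarity problem announced in \cite{OAI} implies a universal bound on the degree \cite[Proposition 15]{P3}.

For a uniform algebra $\A\subseteq C(X)$, Pisier showed that $\ell(\A)\le 2$ if and only if $\A=C(X)$ \cite[Section 5]{P1}. His solution of the Halmos problem \cite{PH} says that the disc algebra has infinite length, and he raised the possibility that every proper uniform algebra does \cite{P1}. In \cite{P4} he asked whether there are uniform algebras of arbitrarily large finite length.

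We answer this question. For each $d\ge3$ there is a compact set $X\subseteq\bbC^2$ such that $P(X)$, the uniform closure of the polynomials on $X$, has length exactly $d$ (Theorem \ref{thm:main}). Two variables are necessary, since for $X\subseteq\bbC$ the length is either at most $2$ or infinite (Proposition \ref{prop:one}). The main difficulty is the lower bound. Properness alone gives $\ell(\A)\ge3$, but to go further one must create enough factorizations of length $d$ without accidentally creating shorter ones.

The plan resembles two constructions of Humeniuk and Ramsey \cite{HR}. In \cite[Proposition 3.8]{HR} they enlarge an operator algebra by infinitely many copies of each of its C$^*$-covers. The enlargement generates only one C$^*$-algebra up to isomorphism, while its lattice of C$^*$-covers is unchanged. Thus adding many copies absorbs one invariant and leaves another intact. In \cite[Theorem 5.8]{HR} they separate an inductive limit from all C$^*$-algebras by means of a distortion which is finite at each stage and tends to infinity. Both have analogues for lengths. Adjoining many independent copies of a fixed block makes a given matrix factor in $d$ steps, and leaves intact a lower bound for the cost of $d-1$ steps. At stage $r$ we insert a matrix for which this bound is of order $\sqrt r$. The direct sums of \cite{HR} cannot serve here, since every representation of a summand extends to the sum. The copies are instead attached as new variables and controlled by averaging over them, as in Cole's root extensions \cite{Cole}.

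Section 2 introduces the lower bound that will be preserved. In Section 3 we construct the block, starting from the port-based teleportation of Ishizaka and Hiroshima \cite{IH}. Section 4 shows that it can be adjoined without loss, Theorem \ref{thm:adjoin}. Section 5 reduces the number of variables to two and proves the main theorem. Section 6 gives consequences for commuting pairs of operators and for C$^*$-covers.

\section{Length and tame factorizations}

We begin by recalling Pisier's definition. For completely bounded maps see \cite{Paulsen}, and for the theorems of Grothendieck and Pietsch see \cite{DJT}.

\begin{definition}
Let $\A$ be a unital operator algebra and $F\in M_n(\A)$. Put
\[
\|F\|_{(d)}=\inf\Big\{\prod_{i=0}^d\|\alpha_i\|\prod_{i=1}^d\|D_i\| \ :\ F=\alpha_0D_1\alpha_1\cdots D_d\alpha_d\Big\},
\]
where the $\alpha_i$ are rectangular scalar matrices and the $D_i$ are diagonal matrices over $\A$. The \textbf{length} $\ell(\A)$ is the least $d\geq 1$ for which there is a constant $C$ with $\|F\|_{(d)}\le C\|F\|$ for all $n$ and $F$. It is infinite if there is no such $d$.
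\end{definition}

By \cite[Remark 4]{P3}, $\|\cdot\|_{(d)}$ is a norm on $M_n(\A)$ and
\begin{equation}\label{eq:trivial}
\|F\|\le\|F\|_{(d)}\le n^2\|F\|.
\end{equation}
If $\|F\|_{(d)}\le C\|F\|$ for all $F$, then clearly $\|u\|_{cb}\le C\|u\|^d$ for all bounded homomorphisms $u$. The converse is the following.

\begin{theorem}[Pisier \cite{P1}, see also {\cite[Theorem 1]{P3}}]\label{thm:pisier}
Let $\A\neq\bbC$ be a unital operator algebra. Every bounded unital homomorphism $u:\A\to B(\cH)$ is completely bounded if and only if $\ell(\A)<\infty$. In that case $\ell(\A)$ is the least real number $\alpha$ for which there is a constant $C$ with $\|u\|_{cb}\le C\|u\|^\alpha$ for all such $u$.
\end{theorem}

\emph{For the rest of the paper $d\ge3$ is fixed and $k=d-1$.}

Diagonal matrices do not survive the averaging that we have in mind, so we work with a larger class of factors. It is defined using the maximal operator space structure \cite{BP} on a Hilbert space.

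\begin{definition}
Let $Y$ be a set and $G:Y\to B(\cH,\cK)$ a function. The \textbf{tame norm} of $G$ is
\[
\tn{G}=\sup\Big\|\sum_s t_s\,C_s\otimes G(y_s)\Big\|.
\]
The supremum is over finite families of points $y_s\in Y$, with repetitions allowed, scalars $t_s$ with $\sum|t_s|^2\le1$, and rectangular matrices $C_s$ such that $\|\sum\xi_sC_s\|\le\|\xi\|_2$ for all scalar vectors $\xi$.

If $H$ is a holomorphic $M_n$-valued function on an open set $\Omega\subseteq\bbC^m$, let
\[
\nu(H;\Omega)=\inf\big\{\tn{G_1}\cdots\tn{G_k}\ :\ H=G_1\cdots G_k\big\},
\]
where the $G_i:\Omega\to B(\cH_i,\cH_{i-1})$ are holomorphic, $\cH_0=\cH_k=\bbC^n$, and the other Hilbert spaces are arbitrary. We set $\nu(H;\emptyset)=0$.
\end{definition}

The tame norm is at least the supremum norm, and the two agree for scalar functions. The tame norm of a finite direct sum is the largest of the tame norms of the summands. It does not increase if $G$ is multiplied by constant contractions, composed with a map into $Y$, or extended by continuity. In particular,
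\begin{equation}\label{eq:nu}
\nu(H;\Omega)\le\|H\|_{(k)},
\end{equation}
where the right side is computed in $H^\infty(\Omega)$.

Limits of factorizations will be taken along a free ultrafilter. The \emph{ultralimit} of a bounded sequence of operators is the induced operator between the ultraproducts of their Hilbert spaces. Its norm is the limit of the norms, and its formation respects sums, products and tensor products with a fixed matrix. Hence a pointwise ultralimit of functions of tame norm at most $1$ again has tame norm at most $1$. For this it is enough that each point lies in all but finitely many of the domains.

\begin{lemma}\label{lem:ultra}
Let $(G_L)$ be a uniformly bounded sequence of $C^1$ operator functions on an open subset of $\bbC^m$. If $\partial G_L/\partial\bar z_j\to0$ uniformly for each $j$, then the pointwise ultralimit is holomorphic.
\end{lemma}

\begin{proof}
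A bounded separately holomorphic function is holomorphic, so we may take $m=1$ and work in a closed disc of radius $R$. By the Cauchy--Pompeiu formula, the difference between $G_L$ and the Cauchy integral of its boundary values tends uniformly to $0$ inside the disc. The $j$th Taylor coefficient of that Cauchy integral has norm at most $R^{-j}\sup\|G_L\|$. So the ultralimit is the sum of the power series whose coefficients are the ultralimits of these coefficients.
\end{proof}

We next describe the averages which preserve the tame norm.

\begin{definition}
A \textbf{matrix measure} $\sigma$ on a compact metric space $Z$ is a finite rectangular matrix of complex Borel measures. We write $\sigma(g)=\int g\,d\sigma$ for bounded Borel functions $g$, and $\sigma(G)=\int d\sigma\otimes G$ for operator functions $G$. We say that $\sigma$ is \textbf{dominated} by a probability measure $\mu$ if $\sigma=R\otimes I$, where $I$ is an identity matrix and $R$ is a matrix measure satisfying the Hilbert--Schmidt estimate
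\[
\|R(g)\|_{HS}\le\|g\|_{L^2(\mu)}
\]
for all $g$. The sizes of $R$ and $I$ make up the \textbf{shape} of $\sigma$.
\end{definition}

A tensor product of contractions between Hilbert spaces is a contraction. So if $\sigma_1,\sigma_2$ are dominated by $\mu_1,\mu_2$, then $\sigma_1\otimes\sigma_2$ is dominated by $\mu_1\otimes\mu_2$. This involves a reordering of tensor factors which depends only on the shapes, and which we suppress.

\begin{lemma}\label{lem:average}
Let $Z$ be a compact metric space.
\begin{itemize}
\item[(i)] Let $\mu$ be a finite positive measure and $\sigma$ a matrix measure with $\|\sigma(g)\|\le\|g\|_{L^2(\mu)}$ for all $g$. If $G$ is a continuous operator function on a compact subset of $Z$, and $\chi$ is a bounded Borel function vanishing off that subset, then
\[
\|\sigma(\chi G)\|\le\|\chi\|_{L^2(\mu)}\tn{G}.
\]
\item[(ii)] For each $y$ in a set $Y$, let $\sigma_y$ be dominated by a probability measure $\mu_y$, with shape independent of $y$, and let $\chi_y$ be the indicator function of a compact set $Z_y\subseteq Z$. If $G(y,z)$ is defined and continuous for $z\in Z_y$, then $\widehat G(y)=\sigma_y(\chi_yG(y,\cdot))$ satisfies $\tn{\widehat G}\le\tn{G}$.
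\end{itemize}
\end{lemma}

\begin{proof}
(i) By uniform approximation we may replace $G$ with $\sum_s1_{B_s}G(z_s)$, where the $B_s$ are disjoint Borel sets. Let $t_s=\|\chi1_{B_s}\|_{L^2(\mu)}$, discard the terms with $t_s=0$, and put $C_s=\sigma(\chi1_{B_s})/t_s$. Then $\|\sum\xi_sC_s\|\le\|\xi\|_2$ and $\sum t_s^2=\|\chi\|^2_{L^2(\mu)}$, and the integral is $\sum t_sC_s\otimes G(z_s)$.

(ii) Let $y_s,t_s,C_s$ be as in the definition of the tame norm, and write $\sigma_{y_s}=R_s\otimes I$. Take one copy of $Z$ for each $s$, with the measure $\mu_{y_s}$. On their disjoint union define $\sigma((g_s)_s)=\sum_sC_s\otimes\sigma_{y_s}(g_s)$. The norm of a block matrix is at most the $\ell^2$ sum of the norms of its blocks, so
\[
\|\sigma((g_s)_s)\|^2\le\sum_{a,b}\Big\|\sum_sR_s(g_s)_{ab}\,C_s\Big\|^2\le\sum_s\|R_s(g_s)\|_{HS}^2\le\sum_s\|g_s\|^2_{L^2(\mu_{y_s})}.
\]
Apply (i) with $\chi=t_s\chi_{y_s}$ on the $s$th copy to get $\|\sum t_sC_s\otimes\widehat G(y_s)\|\le\tn{G}$.
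\end{proof}

As in \cite{PH}, the canonical anticommutation relations provide matrices that are hard to factor. Here and below, $\tau$ denotes the normalized trace of a matrix algebra.

\begin{example}\label{ex:car}
Let $C_1,\dots,C_r\in M_{2^r}$ satisfy $C_iC_j+C_jC_i=0$ and $C_i^*C_j+C_jC_i^*=\delta_{ij}$. Then $\|\sum\xi_jC_j\|=\|\xi\|_2$ and $\|\sum C_j\otimes\overline{C_j}\|\ge\sum\tau(C_jC_j^*)=r/2$. The polynomial
\[
Z_r(z)=r^{-1/2}\sum_{j=1}^rz_j\overline{C_j}
\]
has norm at most $1$ on $\bbD^r$. We claim that
\[
\nu(Z_r;\bbD^r)\ge\frac{\sqrt r}{2k}.
\]
For holomorphic $G$ put $\delta(G)=\sum_jC_j\otimes\partial_jG(0)$. Apply Lemma \ref{lem:average}(i) to Haar measure on $\bbT^r$, the matrix measure $\sum_jC_j\bar\zeta_j\,d\zeta$, and the function $G(t\zeta)$. Letting $t\uparrow1$ gives $\|\delta(G)\|\le\tn{G}$. If $Z_r=G_1\cdots G_k$, the Leibniz rule now gives
\[
\sqrt r/2\le\|\delta(Z_r)\|\le k\,\tn{G_1}\cdots\tn{G_k}.
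\]
\end{example}

\section{Sharing a matrix among $d$ variables}

The aim of this section is to encode a matrix $w$ linearly in a tensor with $d$ legs. A product of length $d$ will recover $w$, but the dependence on $w$ can be moved into any three legs that we choose. All spaces $\bbC^I$ carry the supremum norm unless they are written $\ell^2(I)$. Multilinear maps are identified with linear maps on tensor products, and multilinear forms are regarded as functions on the product of the unit balls.

The first lemma is a version of port-based teleportation \cite{IH} with a square root measurement, compare \cite{BK}. We include a proof of the estimate that we need.

\begin{lemma}\label{lem:ports}
For every $n$ there are finite sets $J$ and $M$, linear maps $w\mapsto w_j$ from $M_n$ to $B(\ell^2(J))$, and positive operators $E_j\in M_n\otimes B(\ell^2(J))$, $j\in M$, such that $\sum_jE_j\le1$ and the following hold.
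\begin{itemize}
\item[(i)] $\sum_j(\id\otimes\tau)(E_j(1\otimes w_j))=w/9$ for all $w\in M_n$.
\item[(ii)] If $w$ is unitary, then the $w_j$ are commuting unitaries which are orthonormal in $L^2(\tau)$. Every $y$ in the C$^*$-algebra they generate has all diagonal entries equal to $\tau(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q=2n$, $M=\{1,\dots,q^2\}$ and $\B=M_q^{\otimes M}$. Write $y^{(j)}$ for the copy of $y\in M_q$ in the $j$th factor of $\B$. In $M_q\otimes\B$ define
\[
P_j=\frac1q\sum_{r,s}e_{rs}\otimes e_{rs}^{(j)},\qquad S=\sum_jP_j,\qquad R=(1+S)^{-1/2},\qquad E_j'=RP_jR.
\]
The $P_j$ are projections and $\sum E_j'\le1$. The normalized partial trace of $P_j$ over the $j$th factor is $q^{-2}$, so $\tau(P_j)=q^{-2}$ and $\tau(P_iP_j)=q^{-4}$ for $i\ne j$. The state $q^2\tau(P_j\,\cdot\,)$ is therefore at most $2$ at $S$, and by Jensen's inequality it is at least $3^{-1/2}$ at $R$. By Cauchy--Schwarz,
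\[
\tau(E_j'P_j)=\tau((P_jRP_j)^2)\ge q^2\tau(P_jR)^2\ge q^{-2}/3.
\]

Define $\Lambda:M_q\to M_q$ by $\Lambda(y)=\sum_j(\id\otimes\tau)(E_j'(1\otimes(y^T)^{(j)}))$. For unitary $U$, each $E'_j$ commutes with $U\otimes\overline U^{\otimes M}$, so $\Lambda(UyU^*)=U\Lambda(y)U^*$. By Schur's lemma, $\Lambda$ acts as a scalar $\lambda$ on the matrices of trace zero, and $\Lambda(1)=\lambda_01$ with $0\le\lambda_0\le1$. Computing the trace of the linear map $\Lambda$ gives
\[
(q^2-1)\lambda+\lambda_0=\sum_{r,s}\Tr(e_{sr}\Lambda(e_{rs}))=q^2\sum_j\tau(E_j'P_j)\ge q^2/3.
\]
Since $q\ge2$, it follows that $\lambda\ge1/9$.

Put $w_j=(w^T\oplus-w^T)^{(j)}$, and let $E_j$ be the compression of $E_j'/(9\lambda)$ to the first $n$ coordinates of $\bbC^q$. Finally, represent $\B$ by left multiplication on $L^2(\B,\tau)=\ell^2(J)$, using an orthonormal basis $(U_s)_{s\in J}$ consisting of unitaries, such as the products of powers of the clock and shift matrices. The diagonal entries of $y\in\B$ are then $\tau(U_s^*yU_s)=\tau(y)$. In particular, this representation preserves $\tau$, and (i) and (ii) follow.
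\end{proof}

Let $e\in\ell^2(J)$ be the unit vector with all coordinates $|J|^{-1/2}$, and let $D(a)$ be the diagonal matrix with diagonal $a$. Define a trilinear map $p_0:\bbC^J\times\bbC^M\times\bbC^J\to M_n$ and a tensor $\phi(w)\in\bbC^J\otimes\bbC^M\otimes\bbC^J$ by
\[
p_0(a,b,c)=(1\otimes e^*D(a))\Big(\sum_jb_jE_j\Big)(1\otimes D(c)e),\qquad\phi(w)_{sjt}=(w_j)_{ts}.
\]
Lemma \ref{lem:ports}(i) says that $p_0(\phi(w))=w/9$.

\begin{lemma}\label{lem:three}
Let $w$ be unitary.
\begin{itemize}
\item[(i)] The projective tensor norm of $\phi(w)$ is at most $2$.
\item[(ii)] Choose any two of the three legs, and let $\rho(g)$ be the vector obtained by applying a bilinear form $g$ to those legs of $\phi(w)$. Then for every finite family $(g_r)$,
\[
\sum_r\|\rho(g_r)\|_2^2\le4\,\Big\|\sum_r|g_r|^2\Big\|_\infty.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $Q_b$ be the joint spectral projections of the $w_j$, indexed by their joint eigenvalues $b\in\bbT^M$. By Lemma \ref{lem:ports}(ii) the vectors $\xi_s^b=\tau(Q_b)^{-1/2}Q_be_s$ are unit vectors, and
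\[
\phi(w)_{sjt}=\sum_b\tau(Q_b)\,b_j\,\langle\xi^b_s,\xi^b_t\rangle.
\]
Grothendieck's inequality, whose constant is less than $2$, says that the functional $\Gamma_b(g)=\sum_{s,t}g(e_s,e_t)\langle\xi^b_s,\xi^b_t\rangle$ on bilinear forms has norm at most $2$. A trilinear form $g$ takes the value $\sum_b\tau(Q_b)\Gamma_b(g(\cdot,b,\cdot))$ at $\phi(w)$, which proves (i).

For the two outer legs, $\rho(g)_j=\sum_b\tau(Q_b)b_j\Gamma_b(g)$. The functions $b\mapsto b_j$ are orthonormal for the weights $\tau(Q_b)$, so Bessel's inequality gives $\|\rho(g)\|_2^2\le\sum_b\tau(Q_b)|\Gamma_b(g)|^2$. Applying $\Gamma_b$ to linear combinations of the $g_r$ shows that $\sum_r|\Gamma_b(g_r)|^2\le4\|\sum_r|g_r|^2\|_\infty$, and (ii) follows in this case.

For the first two legs, $\rho(g)=\sum_b\tau(Q_b)^{1/2}\sum_sg(e_s,b)\xi_s^b$, and the terms for different $b$ are orthogonal. Hence
\[
\sum_r\|\rho(g_r)\|_2^2=\sum_b\tau(Q_b)\Gamma_b(h_b),\qquad\text{where}\quad h_b(a,c)=\sum_rg_r(a,b)\overline{g_r(\bar c,b)}.
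\]
Since $\|h_b\|\le\|\sum_r|g_r|^2\|_\infty$, we again obtain (ii). For the last two legs, use the same argument with the transposes of the $w_j$.
\end{proof}

To pass from three legs to $d$, we write $w$ as a random product of $d-2$ matrices and encode each factor separately. Randomizing a product in this way is a standard device in cryptography, see for example \cite{Kilian}.

\begin{proposition}\label{prop:share}
For every $n$ there are finite sets $I_1,\dots,I_d$, a $d$-linear map $p:\bbC^{I_1}\times\dots\times\bbC^{I_d}\to M_n$ and a linear map $\Phi:M_n\to\bbC^{I_1}\otimes\dots\otimes\bbC^{I_d}$ with the following properties.
\begin{itemize}
\item[(i)] $p(x_1,\dots,x_d)=\alpha_0D_1(x_1)\alpha_1\cdots D_d(x_d)\alpha_d$, where the $\alpha_i$ are scalar contractions and $D_i(x_i)$ is a diagonal matrix whose diagonal entries are coordinates of $x_i$.
\item[(ii)] $p(\Phi(w))=9^{2-d}w$.
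\item[(iii)] For any $1\le i<m<l\le d$ we can write, with the legs put in their natural order,
\[
\Phi(w)=2^{d-3}\,\bbE\Big[(T_i\otimes T_m\otimes T_l)\phi(uwu')\otimes\bigotimes_{j\ne i,m,l}y_j\Big].
\]
Here $T_i,T_m,T_l$ are linear contractions, $u,u'$ are unitaries and $\|y_j\|\le1$. These are random variables on a finite probability space, and none of them depends on $w$.
\end{itemize}
\end{proposition}

\begin{proof}
For $2\le m\le d-1$ let $I_{m,m}=M$, and let $I_{m,i}=J$ for $i\ne m$. Put $I_i=\prod_mI_{m,i}$, so that $\bbC^{I_i}=\bigotimes_m\bbC^{I_{m,i}}$. Using pointwise products in $\bbC^J$, define
\begin{align*}
p_m(x_{m,1},\dots,x_{m,d})&=p_0(x_{m,1}\cdots x_{m,m-1},\ x_{m,m},\ x_{m,m+1}\cdots x_{m,d}),\\
\phi_m(w)&=\sum_{s,j,t}\phi(w)_{sjt}\ e_s^{\otimes(m-1)}\otimes e_j\otimes e_t^{\otimes(d-m)}.
\end{align*}
Then $p_m(\phi_m(w))=w/9$. Let $p$ be the $d$-linear map whose value at elementary tensors $x_i=\bigotimes_mx_{m,i}$ is the ordered product
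\[
p(x_1,\dots,x_d)=\prod_{m=2}^{d-1}p_m(x_{m,1},\dots,x_{m,d}).
\]

For (i), define an operator $V_i(x_i)$ on $\bbC^n\otimes\bigotimes_{m=2}^{d-1}\ell^2(J)$, linearly in $x_i$, as follows. For an elementary tensor it acts by $D(x_{m,i})$ on the $m$th copy of $\ell^2(J)$, for each $m\ne i$. If $1<i<d$, it also acts by $\sum_jx_{i,i}(j)E_j$ on the tensor product of $\bbC^n$ with the $i$th copy. A diagonal matrix on the $m$th copy commutes with everything that does not act on that copy. So we may group the factors of $V_1(x_1)\cdots V_d(x_d)$ according to $m$, and its compression to $\bbC^n\otimes e\otimes\dots\otimes e$ is $p(x_1,\dots,x_d)$. Also $V_i(x)=\sum_{\iota\in I_i}x(\iota)V_{i,\iota}$ with $V_{i,\iota}\ge0$ and $\sum_\iota V_{i,\iota}\le1$. Hence $V_i(x)=\beta_iD_i(x)\beta_i^*$ for the contractive row $\beta_i=[V_{i,\iota}^{1/2}]_\iota$, which proves (i).

Let $\G$ be the group of signed permutation matrices, which spans $M_n$. For $w\in\G$ let $\Xi(w)$ be the average of $v_2\otimes\dots\otimes v_{d-1}$ over all tuples in $\G$ with $v_2\cdots v_{d-1}=w$. For each $m$ we have
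\begin{equation}\label{eq:xi}
\Xi(w)=\bbE\big[v_2\otimes\dots\otimes v_{m-1}\otimes uwu'\otimes v_{m+1}\otimes\dots\otimes v_{d-1}\big],
\end{equation}
where the $v_j$, $j\ne m$, are independent and uniform in $\G$, $u=(v_2\cdots v_{m-1})^{-1}$ and $u'=(v_{m+1}\cdots v_{d-1})^{-1}$. The right sides are linear in $w$ and agree on $\G$. So they define a single linear map $\Xi$ on $M_n$. Put $\Phi=(\phi_2\otimes\dots\otimes\phi_{d-1})\circ\Xi$. Then (ii) holds on $\G$, and hence everywhere.

For (iii), observe that independent uniform sign vectors $\eps_2,\dots,\eps_r\in\{\pm1\}^J$ satisfy
\[
e_s^{\otimes r}=\bbE\big[(\eps_2\cdots\eps_re_s)\otimes\eps_2\otimes\dots\otimes\eps_r\big],
\]
and that any leg can play the role of the first. Therefore, for any $i<m<l$,
\begin{equation}\label{eq:signs}
\phi_m(w)=\bbE\Big[(T\otimes\id\otimes T')\phi(w)\otimes\bigotimes_{j\ne i,m,l}\eps_j\Big],
\end{equation}
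where $T,T'$ are multiplications by sign vectors and the first three legs occupy positions $i,m,l$. Together with Lemma \ref{lem:three}(i), this shows that for every $m'$ and every unitary $v$, the tensor $\phi_{m'}(v)$ is twice a finite convex combination of elementary tensors of vectors of norm at most $1$. Now use \eqref{eq:xi} for the given $m$, expand the $m$th factor by \eqref{eq:signs}, and expand the other $d-3$ factors as such convex combinations.
\end{proof}

If $d$ legs are distributed among $k=d-1$ functions, then some function receives two of them. By (iii), the dependence on $w$ can then be confined to at most two of the functions. This is the reason for the next result, which is all that we will use from this section.

Let $\Delta$ be the closed unit polydisc of $\bbC^{I_1}\oplus\dots\oplus\bbC^{I_d}$, and put
\[
\Pi=9^{d-2}(4k)^d\,p,\qquad K=(36d)^d.
\]
Then $\Pi(0)=0$ and $\|\Pi\|\le K$ on $\Delta$. Note that $K$ does not depend on $n$.

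\begin{proposition}\label{prop:scheme}
There is a finite probability space $\Theta$ with the following properties. For $\omega\in\Theta$, $1\le i\le k$ and $w\in M_n$ with $\|w\|\le1/2$, there are probability measures $\mu^w$ and $\mu_i^{\omega,w}$ on $\Delta$, and a matrix measure $\sigma_i^{\omega,w}$ dominated by $\mu_i^{\omega,w}$, with shape independent of $w$, such that:
\begin{itemize}
\item[(a)] $\bbE_\omega\big[\sigma_1^{\omega,w}(g_1)\cdots\sigma_k^{\omega,w}(g_k)\big]=\int g_1\cdots g_k\,d\mu^w$ for all $g_1,\dots,g_k\in P(\Delta)$;
\item[(b)] $\int\Pi\,d\mu^w=w$ and $\int\Pi\,d\mu_i^{\omega,w}=t_i(\omega)w$, where the scalars $t_i(\omega)$ have mean $1$;
\item[(c)] $\sigma_i^{\omega,w}$ depends smoothly on $w$ within a finite-dimensional space of matrix measures. Each derivative $\partial\sigma_i^{\omega,w}/\partial\bar w_{rs}$ annihilates $P(\Delta)$, and is $c$ times a matrix measure of the same shape dominated by $\mu_i^{\omega,w}$, for a constant $c$ independent of $w$.
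\end{itemize}
\end{proposition}

\begin{proof}
For $g\in P(\Delta)$ and $S\subseteq[d]=\{1,\dots,d\}$, let $g^S$ be the part of the Taylor series of $g$ which has degree one in $x_m$ for each $m\in S$ and degree zero in the other blocks of variables. Thus $g^\emptyset=g(0)$, and $g^S(x)$ is the Fourier coefficient of $\zeta\mapsto g(\zeta_1x_1,\dots,\zeta_dx_d)$ at the character $\zeta^S=\prod_{m\in S}\zeta_m$ of $\bbT^d$. For $S\ne\emptyset$ we have
\begin{equation}\label{eq:fourier}
|g(0)|+\tfrac12\|g^S\|_\infty\le\|g\|_\infty,\qquad\sum_r|g_r(0)|^2+\Big\|\sum_r|g_r^S|^2\Big\|_\infty\le\Big\|\sum_r|g_r|^2\Big\|_\infty.
\end{equation}
The first inequality comes from integrating against the probability densities $1+\operatorname{Re}(\theta\overline{\zeta^S})$ with $|\theta|=1$. The second is Bessel's inequality.

Let $\kappa=4^{-d}$. By Proposition \ref{prop:share}(iii) and Lemma \ref{lem:three}(i), the projective norm of $\Phi(w)$ is at most $2^{d-2}$ for unitary $w$, and hence whenever $\|w\|\le 1$. For such $w$, \eqref{eq:fourier} shows that
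\[
\psi_w(g)=g(0)+\kappa k^{-d}\langle\Phi(w),g^{[d]}\rangle
\]
is a unital contractive functional on $P(\Delta)$. Let $\mu^w$ be a probability measure representing it. Proposition \ref{prop:share}(ii) gives $\int\Pi\,d\mu^w=w$. Moreover, $\psi_w(g_1\cdots g_k)$ is the average of
\begin{equation}\label{eq:bracket}
\prod_{h=1}^kg_h(0)+\kappa\Big\langle\Phi(w),\prod_{h=1}^kg_h^{S_h}\Big\rangle
\end{equation}
over the $k^d$ ordered partitions $(S_1,\dots,S_k)$ of $[d]$, with empty parts allowed. We first write each expression \eqref{eq:bracket} as $\bbE[\sigma_1(g_1)\cdots\sigma_k(g_k)]$, for random maps $\sigma_h$ on $P(\Delta)$ which are complex affine functions of $w\in M_n$.

\smallskip
\emph{Case 1: $S_i=[d]$ for some $i$.} Take $\sigma_i(g)=g(0)+\kappa\langle\Phi(w),g^{[d]}\rangle$, and $\sigma_h(g)=g(0)$ for $h\ne i$.

\smallskip
\emph{Case 2: no part is $[d]$.} Since $k<d$, some $S_i$ has at least two elements, and some other $S_j$ is nonempty. Apply Proposition \ref{prop:share}(iii) to a triple consisting of two elements of $S_i$ and one element of $S_j$. Composing with the contractions $T$ in these three variables and substituting the vectors $y$ for the others turns $g^{S_i}$ into a bilinear form and $g^{S_j}$ into a linear form. Let $\rho_i(g)$ be the vector obtained by applying this bilinear form to $\phi(uwu')$, and let $\rho_j(g)$ be the coefficient vector of the linear form. With a dot for the bilinear pairing of vectors,
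\[
\Big\langle\Phi(w),\prod_hg_h^{S_h}\Big\rangle=2^{d-3}\,\bbE\Big[\big(\rho_i(g_i)\cdot\rho_j(g_j)\big)\prod_{h\ne i,j}g_h^{S_h}(y)\Big].
\]
Let $N$ be the set of $h\ne i,j$ with $S_h\ne\emptyset$, so that $|N|\le d-3$. Take further independent uniform signs $\eps_h$, $h\in N$, and put $\beta=\kappa2^{d-3+|N|}\prod_{h\in N}\eps_h$. Then $|\beta|\le1/2$. Define
\[
\sigma_i(g)=(g(0),\beta\rho_i(g)),\qquad\sigma_j(g)=(g(0),\rho_j(g)),\qquad\sigma_h(g)=g(0)+\tfrac12\eps_hg^{S_h}(y)\quad(h\in N),
\]
and $\sigma_h(g)=g(0)$ for the remaining $h$. Write whichever of $\sigma_i,\sigma_j$ comes first as a row and the other as a column, and multiply the scalar maps between them by an identity matrix. In the product $\sigma_1(g_1)\cdots\sigma_k(g_k)$ only two terms survive averaging over the signs, and their expectation is \eqref{eq:bracket}.

\smallskip
Let $\Theta$ record a uniformly random partition together with the further random choices made for it. Put $t_i(\omega)=k^d$ if $S_i=[d]$, and $t_i(\omega)=0$ otherwise. Then $t_i$ has mean $1$, and our maps satisfy (a). It remains to extend them to matrix measures.

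First let $w=v$ be unitary. By \eqref{eq:fourier} each scalar map $\sigma_h$ is unital and contractive. So it extends to a probability measure, which dominates itself, and $\sigma_h(\Pi)=t_h(\omega)v$. If $\sigma$ is one of the vector-valued maps, then Lemma \ref{lem:three}(ii) for $\rho_i$, Parseval's identity for $\rho_j$, and \eqref{eq:fourier} give
\[
\sum_r\|\sigma(g_r)\|_2^2\le\Big\|\sum_r|g_r|^2\Big\|_\infty.
\]
By Pietsch's domination theorem there is a probability measure $\mu$ on $\Delta$ with $\|\sigma(g)\|_2\le\|g\|_{L^2(\mu)}$ for $g\in P(\Delta)$. Composing with the orthogonal projection of $L^2(\mu)$ onto the closure of $P(\Delta)$ extends $\sigma$ to a matrix measure dominated by $\mu$. The functional $g\mapsto g(0)$ is contractive for the $L^2(\mu)$ norm and takes the value $1$ at the unit vector $1$. It is therefore the inner product with $1$, and so $\int\Pi\,d\mu=\Pi(0)=0$. Thus in all cases we have matrix measures $\tilde\sigma_i^{\omega,v}$ dominated by probability measures $\tilde\mu_i^{\omega,v}$ with $\int\Pi\,d\tilde\mu_i^{\omega,v}=t_i(\omega)v$.

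Now choose a finite set $V$ of unitaries whose convex hull contains $\{\|w\|\le1/2\}$ in its interior. On that interior there are smooth functions $\lambda_v>0$ with $\sum_v\lambda_v(w)=1$ and $\sum_v\lambda_v(w)v=w$. Indeed, real affine functions with these properties exist near each point, and they can be patched by a partition of unity. Define
\[
\sigma_i^{\omega,w}=\sum_{v\in V}\lambda_v(w)\tilde\sigma_i^{\omega,v},\qquad\mu_i^{\omega,w}=\sum_{v\in V}\lambda_v(w)\tilde\mu_i^{\omega,v}.
\]
Domination follows from convexity, and (b) is clear. On $P(\Delta)$ the measure $\sigma_i^{\omega,w}$ agrees with the map constructed for $w$, because that map is affine in $w$. This gives (a). Since the map is complex affine, it also shows that the derivatives in (c) annihilate $P(\Delta)$. Finally, $|\partial\lambda_v/\partial\bar w_{rs}|\le c\lambda_v$ on $\{\|w\|\le1/2\}$ for some $c$ by compactness, which gives the rest of (c).
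\end{proof}

\section{Adjoining a factorization}

Let $\Omega\subseteq\bbC^2$ be bounded and open, and let $F$ be an $M_n$-valued polynomial with $\|F\|\le1/2$ on $\Omega$. Take $\Delta$ and $\Pi$ as above for this $n$, and let $U$ be the interior of $2\Delta$. For $a=(a_1,\dots,a_L)\in U^L$ put $\Pi_L(a)=L^{-1}\sum_l\Pi(a_l)$, and define
\[
\Omega[L]=\{(z,a)\in\Omega\times U^L\ :\ \|F(z)-\Pi_L(a)\|<1/4\}.
\]
On $\Omega[L]$ the matrix $F$ is close to an average of products of length $d$, each of cost at most $2^dK$. We now show that the new variables are asymptotically of no help for tame factorizations of length $k$.

\begin{theorem}\label{thm:adjoin}
If $H$ is a holomorphic matrix function on $\Omega$, also regarded as a function on $\Omega[L]$, then
\[
\liminf_{L\to\infty}\nu(H;\Omega[L])\ge\nu(H;\Omega).
\]
\end{theorem}

\begin{proof}
By scaling, it suffices to assume that for infinitely many $L$ there is a holomorphic factorization $H=G_1\cdots G_k$ on $\Omega[L]$ with $\tn{G_i}\le1$, and to prove that $\nu(H;\Omega)\le1$. We consider only these $L$, and suppress the dependence of $G_i$ on $L$. The idea is to average each $G_i$ over $a$. Since $G_i$ is not defined on all of $\Omega\times\Delta^L$, cutoffs are needed.

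\smallskip
\emph{Cutoffs.} Put $\eta=1/32$ and assume that $K/L\le\eta$. A \emph{cutoff for} $w$ is the indicator function of a compact subset of $\Delta^L$ which contains $\{\|\Pi_L-w\|\le3\eta\}$ and is contained in $\{\|\Pi_L-w\|\le7\eta\}$. The function $G_i(z,\cdot)$ is holomorphic near the support of any cutoff for $F(z)$.

Let $\chi_w$ be the indicator function of $\{a\in\Delta^L:\|\Pi_L(a)-w\|\le5\eta\}$, and let $\chi_{w,l}(a)$ be the value of $\chi_w$ at the point obtained by replacing $a_l$ with $0$. This replacement changes $\Pi_L$ by at most $\eta$. So $\chi_{w'}$ and $\chi_{w',l}$ are cutoffs for $w$ whenever $\|w-w'\|\le\eta$, and $\chi_{w',l}$ does not depend on $a_l$.

Hoeffding's inequality \cite{Hoeffding} says that an average of $L$ independent real variables bounded by $K$ deviates from its mean by more than $t$ with probability at most $2\exp(-Lt^2/2K^2)$. Apply it to the real and imaginary parts of the entries of $\Pi_L$. We obtain numbers $\delta_L$, depending only on $n$, $K$ and $L$, with $L\delta_L\to0$ and the following property. If $\mu$ is a product probability measure on $\Delta^L$ and $\|\int\Pi_L\,d\mu-w\|\le\eta$, then
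\begin{equation}\label{eq:conc}
\|1-\chi\|_{L^2(\mu)}\le\delta_L\quad\text{and}\quad\|\chi-\chi'\|_{L^2(\mu)}\le\delta_L
\end{equation}
for all cutoffs $\chi,\chi'$ for $w$.

\smallskip
\emph{The averaged factors.} For $\bw=(\omega_1,\dots,\omega_L)\in\Theta^L$, the matrix measure $\sigma_i^{\bw,w}=\bigotimes_l\sigma_i^{\omega_l,w}$ is dominated by $\mu_i^{\bw,w}=\bigotimes_l\mu_i^{\omega_l,w}$. Call $\bw$ \emph{typical} if $|L^{-1}\sum_lt_i(\omega_l)-1|\le\eta$ for all $i$. The probability of this tends to $1$. By Proposition \ref{prop:scheme}(b), \eqref{eq:conc} applies to $\mu_i^{\bw,w}$ for typical $\bw$. Define
\[
\widehat G_i(z)=\bigoplus_{\bw\text{ typical}}\sigma_i^{\bw,F(z)}\big(\chi_{F(z)}G_i(z,\cdot)\big),\qquad z\in\Omega.
\]
By Lemma \ref{lem:average}(ii), $\tn{\widehat G_i}\le1$. Let $\beta$ be the contractive column with entries $\mathbb P(\bw)^{1/2}I$, for $\bw$ typical. We will prove that the ultralimit of each $\widehat G_i$ is holomorphic, and that
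\begin{equation}\label{eq:product}
\beta^*\widehat G_1(z)\cdots\widehat G_k(z)\beta\longrightarrow H(z).
\end{equation}
Absorbing $\beta^*$ and $\beta$ into the outer factors and taking ultralimits then gives $\nu(H;\Omega)\le1$.

\smallskip
\emph{Holomorphy.} Fix $z_0\in\Omega$, put $w_0=F(z_0)$, and work in a small ball about $z_0$ on which $\|F-w_0\|\le\eta$. By Lemma \ref{lem:average}(i) and \eqref{eq:conc}, each summand of $\widehat G_i(z)$ is within $\delta_L$ of the smooth function
\[
\widetilde G(z)=\sigma_i^{\bw,F(z)}\big(\chi_{w_0}G_i(z,\cdot)\big).
\]
As $G_i$ is holomorphic, a derivative with respect to $\bar z_j$ falls only on the measure. So
\[
\frac{\partial\widetilde G}{\partial\bar z_j}(z)=\sum_{l=1}^L\dot\sigma_l\big(\chi_{w_0}G_i(z,\cdot)\big),
\]
where $\dot\sigma_l$ is obtained by differentiating the $l$th tensor factor of $\sigma_i^{\bw,F(z)}$. Since $F$ is holomorphic, Proposition \ref{prop:scheme}(c) shows that the differentiated factor annihilates $P(\Delta)$. It also shows that $\dot\sigma_l/c'$ is dominated by $\mu_i^{\bw,F(z)}$, for a constant $c'$ independent of $L$, $l$, $\bw$ and $z$.

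With the other variables fixed, $\chi_{w_0,l}G_i(z,\cdot)$ is holomorphic in $a_l$ on a neighbourhood of $\Delta$. Hence $\dot\sigma_l$ annihilates it, and
\[
\big\|\dot\sigma_l\big(\chi_{w_0}G_i(z,\cdot)\big)\big\|=\big\|\dot\sigma_l\big((\chi_{w_0}-\chi_{w_0,l})G_i(z,\cdot)\big)\big\|\le c'\delta_L.
\]
Thus $\|\partial\widetilde G/\partial\bar z_j\|\le c'L\delta_L\to0$, uniformly over typical $\bw$. Lemma \ref{lem:ultra}, applied to the direct sums of the functions $\widetilde G$, shows that the ultralimit of $\widehat G_i$ is holomorphic near $z_0$.

\smallskip
\emph{The product.} Fix $z$ and put $w=F(z)$. We change one variable at a time, as in Lindeberg's proof of the central limit theorem. Let $\omega_1,\dots,\omega_L\in\Theta$ and $a_1,\dots,a_L\in\Delta$ be independent, with each $a_l$ distributed according to $\mu^w$. Write $\mathrm{ev}_a$ for the point mass at $a$. For $0\le l\le L$ and a cutoff $\chi$ for $w$, define
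\[
N_l(\chi)=\bbE\prod_{i=1}^k\big(\sigma_i^{\omega_1,w}\otimes\dots\otimes\sigma_i^{\omega_l,w}\otimes\mathrm{ev}_{a_{l+1}}\otimes\dots\otimes\mathrm{ev}_{a_L}\big)\big(\chi G_i(z,\cdot)\big).
\]
The matrix measure in the $i$th factor is dominated by a random probability measure whose expectation is
\[
(\bbE_\omega\mu_i^{\omega,w})^{\otimes l}\otimes(\mu^w)^{\otimes(L-l)}.
\]
This is a product measure under which $\Pi_L$ has mean $w$. Each of the $k$ factors has norm at most $1$. So Lemma \ref{lem:average}(i), Cauchy--Schwarz and \eqref{eq:conc} give
\begin{equation}\label{eq:change}
\|N_l(\chi)-N_l(\chi')\|\le k\delta_L
\end{equation}
for any two cutoffs for $w$.

Next, $N_l(\chi_{w,l})=N_{l-1}(\chi_{w,l})$. To see this, fix the random choices in all positions other than $l$, and integrate each $\chi_{w,l}G_i(z,\cdot)$ in those positions. What remains are $k$ operator functions of $a_l$, holomorphic near $\Delta$. Proposition \ref{prop:scheme}(a) extends to such functions by multilinearity and approximation by Taylor polynomials, and it is exactly the asserted equality.

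Using \eqref{eq:change} twice for each $l$, we conclude that $\|N_L(\chi_w)-N_0(\chi_w)\|\le2kL\delta_L\to0$. Since $G_1\cdots G_k=H$, we have $N_0(\chi_w)=\big(\int\chi_w\,d(\mu^w)^{\otimes L}\big)H(z)$, which tends to $H(z)$ by \eqref{eq:conc}. Finally, the left side of \eqref{eq:product} differs from $N_L(\chi_w)$ by at most the probability that $\bw$ is not typical. This proves \eqref{eq:product}.
\end{proof}

\section{Are two generators enough?}

Each use of Theorem \ref{thm:adjoin} introduces many variables. We remove them by restricting to the graph of a polynomial map on $\bbC^2$ which passes through a fine network of curves. Unwanted crossings in $\bbC^2$ are eliminated by a rational shear, a device also used in the embedding theory of Riemann surfaces \cite{FW}.

\begin{theorem}\label{thm:graph}
Let $W\subseteq\bbC^2\times\bbC^N$ be bounded and open, and let $H_1,\dots,H_b$ be matrix polynomials with $\nu(H_j;W)>c_j>0$. Then there is a polynomial map $f:\bbC^2\to\bbC^N$ such that, with $\Omega_f=\{z:(z,f(z))\in W\}$ and $H_j^f(z)=H_j(z,f(z))$,
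\[
\nu(H_j^f;\Omega_f)>c_j\qquad(1\le j\le b).
\]
\end{theorem}

\begin{proof}
By a \emph{curve} we mean a map $\gamma(t)=(t,h(t),g(t))$, where $h:\bbC\to\bbC$ and $g:\bbC\to\bbC^N$ are polynomial. We call $h$ its \emph{height}, and call $\gamma$ a \emph{line} if $h$ and $g$ are affine. Choose a dense sequence of lines $\gamma_1,\gamma_2,\dots$ with distinct heights. Choose also nonempty finite sets $Q_2\subseteq Q_3\subseteq\cdots$ with dense union in $\bbC$.

\smallskip
\emph{The networks.} Fix $r\ge2$. For each pair of distinct indices $j,j'\le r$ and each $(s_0,s_0')\in Q_r^2$, choose $s,s'$ within $1/r$ of $s_0,s_0'$ respectively. Call these numbers \emph{junction times}. We choose them all distinct, and so that the heights of $\gamma_1,\dots,\gamma_r$ take $r$ different values at each of them. The corresponding \emph{connector} is the line through $\gamma_j(s)$ and $\gamma_{j'}(s')$, with $\theta(t-s)(t-s')$ added to its height. Here each connector has its own parameter $\theta$, with $|\theta|\le1/\operatorname{diam}W$. Let $\N_r$ consist of $\gamma_1,\dots,\gamma_r$ and the connectors.

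Varying $\theta$ changes the height of a connector at every junction time other than its own, and changes the derivative of its height at its own two. So for generic parameters the following holds. At each junction time exactly two curves of $\N_r$ have the same height, namely the line and the connector which meet there, and the difference of their heights has a simple zero. In particular, the heights are distinct polynomials.

\smallskip
\emph{The polynomial maps.} List the curves of $\N_r$ as $(t,h_m,g_m)$ for $1\le m\le m_0$. Let $q$ be a nonzero polynomial whose zeros are those zeros of $\prod_{m<m'}(h_m-h_{m'})$ which are not junction times. There is a $\bbC^N$-valued polynomial $f_0$ in $t$, $1/q(t)$ and $y$ such that $f_0(t,h_m(t))=g_m(t)$ for all $m$. Indeed, if $f_0$ works for all indices below $m$, add to it
\[
\frac{g_m(t)-f_0(t,h_m(t))}{\prod_{m'<m}(h_m(t)-h_{m'}(t))}\ \prod_{m'<m}(y-h_{m'}(t)).
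\]
At a junction time the denominator has at most a simple zero, and if it vanishes then so does the numerator. So the fraction has poles only at zeros of $q$.

For $\eps>0$ and $\gamma=(t,h,g)\in\N_r$, put $\gamma^\eps=(t,h+\eps/q,g)$, defined where $q\ne0$. The polynomial
\[
\prod_{m=1}^{m_0}\big(q(t)(y-h_m(t))-\eps\big)
\]
vanishes along every $\gamma^\eps$, and has the form $(-\eps)^{m_0}(1-q(t)R(t,y))$ for a polynomial $R$. Thus $1/q=R$ along every $\gamma^\eps$. Replacing $1/q$ by $R$ throughout $f_0(t,y-\eps/q)$ gives a polynomial map $f_{r,\eps}:\bbC^2\to\bbC^N$ whose graph contains all of the $\gamma^\eps$.

It is now enough to prove that, for every matrix polynomial $H$,
\begin{equation}\label{eq:double}
\liminf_{r\to\infty}\ \liminf_{\eps\to0}\ \nu(H^{f_{r,\eps}};\Omega_{f_{r,\eps}})\ge\nu(H;W).
\end{equation}
For then we may take $f=f_{r,\eps}$ with $r$ large and $\eps$ small.

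\smallskip
\emph{The limit in $\eps$.} By scaling, suppose that the left side of \eqref{eq:double} is less than $1$. For infinitely many $r$ there is then a sequence $\eps\to0$ along which $H^{f_{r,\eps}}$ has holomorphic factors of tame norm at most $1$. Compose them with the first two coordinates of $\gamma^\eps$ and take ultralimits in $\eps$. Since $\gamma^\eps\to\gamma$ locally uniformly where $q\ne0$, we obtain holomorphic functions $G_{i,\gamma}$ on $\gamma^{-1}(W)\setminus\{q=0\}$, for $\gamma\in\N_r$. They are bounded, so they extend holomorphically to $\gamma^{-1}(W)$.

We have $G_{1,\gamma}\cdots G_{k,\gamma}=H\circ\gamma$. For each $i$, the $G_{i,\gamma}$ together form a function of tame norm at most $1$ on the disjoint union of their domains. The functions on a line and on a connector agree at their junction, whenever it lies in $W$, because the perturbed curves still meet there.

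Consider a connector joining $x=\gamma_j(s)$ to $x'=\gamma_{j'}(s')$. Suppose that $|x-x'|<\rho$ and that $W$ contains the closed Euclidean ball of radius $2\rho$ about $x$. The disc $|t-s|<\rho|s-s'|/|x-x'|$ contains $s'$ and has radius at most $\rho$. On this disc the line through $x$ and $x'$ stays within $\rho$ of $x$, and the quadratic term is at most $2\rho^2|\theta|\le\rho$. So the connector maps the disc into $W$, and the Schwarz lemma gives
\begin{equation}\label{eq:lip}
\|G_{i,\gamma_j}(s)-G_{i,\gamma_{j'}}(s')\|\le2|x-x'|/\rho.
\end{equation}

\smallskip
\emph{The limit in $r$.} Take ultralimits in $r$ of the functions $G_{i,\gamma_j}$. For fixed $j$ these functions are equicontinuous on compact subsets of $\gamma_j^{-1}(W)$, and for $j\neq j'$ the pairs of junction times become dense in $\bbC^2$. Hence the limits satisfy \eqref{eq:lip} for all $s,s'$ for which $x,x'$ meet the conditions above. For $j=j'$ the same estimate follows directly from the Schwarz lemma.

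The limits therefore define a locally Lipschitz function on a dense subset of $W$, which extends to a continuous function $G_i$ on $W$. We have $\tn{G_i}\le1$ and $G_1\cdots G_k=H$. Each $G_i$ is holomorphic along every $\gamma_j$, and so by continuity along every line. The directions of our lines span $\bbC^{2+N}$, so $G_i$ is separately holomorphic in suitable linear coordinates, and hence holomorphic. Thus $\nu(H;W)\le1$, which proves \eqref{eq:double}.
\end{proof}

We can now assemble the examples.

\begin{theorem}\label{thm:main}
For every integer $d\ge3$ there is a compact polynomially convex set $X_d\subseteq\bbC^2$ such that $P(X_d)$ has length and similarity degree exactly $d$. Every bounded unital homomorphism $u:P(X_d)\to B(\cH)$ satisfies
\[
\|u\|_{cb}\le4(72d)^d\,\|u\|^d.
\]
\end{theorem}

\begin{proof}
Let $F_1,F_2,\dots$ list all square matrix polynomials on $\bbC^2$ with coefficients in $\mathbb Q+i\mathbb Q$. We list each of them infinitely often and take $F_1=1$. We construct nonempty open sets $\bbD^2=\Omega_0\supseteq\Omega_1\supseteq\cdots$ and matrix polynomials $H_1,H_2,\dots$ on $\bbC^2$ such that:
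\begin{itemize}
\item[(1)] $\|H_r\|\le1$ on $\Omega_r$, and $\nu(H_r;\Omega_j)>\sqrt r/(3k)$ whenever $r\le j$.
\item[(2)] If $\|F_j\|\le1/2$ on $\Omega_{j-1}$, then $\|F_j-\Pi_L\circ a\|<1/4$ on $\Omega_j$ for some $L$ and some polynomial map $a$ whose coordinates have modulus less than $2$ on $\Omega_j$. Here $\Pi_L$ is formed for the size of $F_j$.
\end{itemize}

Suppose that $\Omega_{j-1}$ and $H_1,\dots,H_{j-1}$ have been chosen. If $\|F_j\|\le1/2$ on $\Omega_{j-1}$, let $V=\Omega_{j-1}[L]$, formed for $F_j$. By Theorem \ref{thm:adjoin} we can take $L$ so large that $\nu(H_r;V)>\sqrt r/(3k)$ for all $r<j$. Otherwise let $V=\Omega_{j-1}$. The set $V$ is nonempty, since $V=\Omega_0$ if $j=1$ and $\nu(H_1;V)>0$ if $j>1$.

Put $W=V\times\bbD^j$, and regard the polynomial $Z_j$ of Example \ref{ex:car} as a function of the last $j$ variables. Restricting factorizations to slices shows that $\nu(H_r;W)>\sqrt r/(3k)$ for $r<j$ and that $\nu(Z_j;W)\ge\sqrt j/(2k)$. Apply Theorem \ref{thm:graph} to these $j$ polynomials, with $c_r=\sqrt r/(3k)$, and set $\Omega_j=\Omega_f$ and $H_j=Z_j^f$. Then (1) and (2) hold, with $a$ given by the appropriate coordinates of $f$.

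Let $X=\bigcap_j\overline{\Omega_j}$. By compactness $X$ is nonempty, and the supremum norm of any matrix polynomial on $\Omega_j$ decreases to its supremum norm on $X$. We compute the length of $P(X)$.

For the upper bound, fix $n$ and let $C_n$ be the least constant such that $\|F\|_{(d)}\le C_n\|F\|$ on $M_n(P(X))$. It is finite by \eqref{eq:trivial}. If $F$ is in our list and $\|F\|_X<1/2$, then $F=F_j$ for some $j$ to which (2) applies. Proposition \ref{prop:share}(i) and the triangle inequality give $\|\Pi_L\circ a\|_{(d)}\le2^dK$. Therefore
\[
\|F\|_{(d)}\le2^dK+C_n/4.
\]
Such $F$ are dense in the ball of radius $1/2$, so $C_n/2\le2^dK+C_n/4$. Thus $C_n\le4(72d)^d$ for all $n$. This gives $\ell(P(X))\le d$ and the stated estimate.

For the lower bound, suppose that $\|H_r\|_{(k)}<c$ in $P(X)$, and let $n$ be the size of $H_r$. Approximate the diagonal entries in a factorization of $H_r$ by polynomials. We obtain a matrix polynomial $H'=\alpha_0D_1\cdots D_k\alpha_k$ with
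\[
\prod_i\|\alpha_i\|\prod_i\|D_i\|_X+n^2\|H_r-H'\|_X<c.
\]
The same inequality holds with $\Omega_j$ in place of $X$ for large $j$. By \eqref{eq:trivial} and \eqref{eq:nu} we get $\nu(H_r;\Omega_j)<c$, and so $c>\sqrt r/(3k)$ by (1). Hence $\|H_r\|_{(k)}\ge\sqrt r/(3k)$ while $\|H_r\|_X\le1$, which shows that $\ell(P(X))>k=d-1$.

So $\ell(P(X))=d$, and this is the similarity degree by Theorem \ref{thm:pisier}. Finally, let $X_d$ be the polynomial hull of $X$. Then $P(X_d)=P(X)$ completely isometrically.
\end{proof}

The lengths $1$, $2$ and $\infty$ are attained by $\bbC\oplus\bbC$, $C([0,1])$ and the disc algebra \cite{P1,PH}. So every possible length occurs among uniform algebras with two generators. With one generator only these three values occur, as an easy consequence of Pisier's example.

\begin{proposition}\label{prop:one}
If $X\subseteq\bbC$ is compact, then $\ell(P(X))\le2$ or $\ell(P(X))=\infty$.
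\end{proposition}

\begin{proof}
We may assume that $X$ has connected complement. If it has empty interior, then $P(X)=C(X)$ by Mergelyan's theorem, and the length is at most $2$. Otherwise, let $\psi:U\to\bbD$ be a conformal map from a component of the interior onto the disc. By the Farrell--Rubel--Shields theorem \cite[Chapter VI]{Gamelin}, there are polynomials $p_j$ with $\|p_j\|_X\le1$ which converge to $\psi$ pointwise on $U$.

By \cite{PH} there is an operator $T$ which is polynomially bounded but not completely polynomially bounded. For $0<t<1$, the homomorphisms $u_t(g)=(g\circ\psi^{-1})(tT)$ of $P(X)$ are uniformly bounded, and $u_t(p_j)\to tT$ in norm. So for any matrix polynomial $Q$,
\[
\|Q(tT)\|=\lim_j\|u_t(Q\circ p_j)\|\le\|u_t\|_{cb}\|Q\|_{\bbD}.
\]
If the length were finite, then $\sup_t\|u_t\|_{cb}$ would be finite. Letting $t\uparrow1$ would show that $T$ is completely polynomially bounded.
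\end{proof}

\section{Commuting pairs and C*-covers}

\subsection{Similarity and dilation}

Theorem \ref{thm:main} says that the Halmos problem has a positive answer over $X_d$, with a prescribed rate of growth for the similarity.

\begin{corollary}
Let $T=(T_1,T_2)$ be a commuting pair of operators with $\|p(T)\|\le c\|p\|_{X_d}$ for all scalar polynomials $p$. Then there is an invertible $S$ with
\[
\|S\|\|S^{-1}\|\le4(72d)^d\,c^d
\]
such that $STS^{-1}$ dilates to a commuting normal pair with joint spectrum in $X_d$. No bound of the form $Cc^\alpha$ with $\alpha<d$ holds for all such $T$ and $c$.
\end{corollary}

\begin{proof}
Let $u$ be the homomorphism of $P(X_d)$ determined by $T$. By Paulsen's similarity theorem, $\|u\|_{cb}$ is the least value of $\|S\|\|S^{-1}\|$ for which $Su(\cdot)S^{-1}$ is completely contractive. By Arveson's dilation theorem, complete contractivity is equivalent to the existence of the normal dilation. Both results are in \cite[Chapters 7 and 9]{Paulsen}. Now apply Theorems \ref{thm:main} and \ref{thm:pisier}.
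\end{proof}

\subsection{C*-covers}

In \cite[Theorem 5.8]{HR} an operator algebra is separated from the C$^*$-algebras up to completely bounded isomorphism. For our algebras there is no difference between bounded and completely bounded isomorphisms, just as for $C(X)$. Their C$^*$-covers nevertheless show that they are not selfadjoint.

\begin{corollary}
Let $\A=P(X_d)$ with $d\ge3$.
\begin{itemize}
\item[(i)] Every bounded isomorphism of $\A$ onto a unital operator algebra is completely bounded, and so is its inverse.
\item[(ii)] $\A$ is not isomorphic to a C$^*$-algebra.
\item[(iii)] The lattice of C$^*$-covers of $\A$ is uncountable.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), the isomorphism is completely bounded by Theorem \ref{thm:main}. Its inverse is completely bounded because it takes values in a commutative C$^*$-algebra.

For (ii), such a C$^*$-algebra would be commutative. The isomorphism would preserve spectral radii, so it would be isometric and hence completely isometric. This would give $\ell(\A)\le2$.

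For (iii), the proof of \cite[Proposition 3.4]{HR} gives a $*$-representation $\pi$ of the commutative C$^*$-algebra $C^*_e(\A)$ and a subspace which is invariant but not reducing for $\pi(\A)$. The restriction of a normal operator to a non-reducing invariant subspace is not normal. So $C^*_{\max}(\A)$ is not commutative, and the lattice has more than one point. By the dichotomy of \cite{HRS}, a lattice of C$^*$-covers with more than one point is uncountable.
\end{proof}

Proposition \ref{prop:one} does not cover rational functions of one variable, and our construction needs the second coordinate in order to separate curves. This leaves the following.

\begin{question}
Is there a compact set $X\subseteq\bbC$ for which the uniform closure $R(X)$ of the rational functions with poles off $X$ has finite length greater than $2$?
\end{question}

\end{document}
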